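\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\hgt}{\operatorname{ht}}
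\newcommand{\das}{\dashrightarrow}

\begin{document}
\title[Weighted strong factorization of threefolds]{Weighted Strong Factorization of Threefolds in Arbitrary Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the weighted form of the strong factorization conjecture in dimension three, with no restriction on the characteristic: a proper birational map between regular excellent threefolds is a sequence of weighted blowings up followed by a sequence of weighted blowings down.
\end{abstract}

\maketitle
\tableofcontents
\addtocounter{section}{-1}

\section{Introduction}

A {\em threefold} is an integral, separated, excellent noetherian scheme of dimension 3. No base field is assumed. We abbreviate ``simple normal crossings'' to {\em snc}.

\subsection{Statement of the main result}

A {\em weighted blowing up} is a projective birational morphism with one exceptional divisor which is given, in local toric charts, by a star subdivision of a simplicial cone. Blowing up a regular irreducible center on a regular scheme is the case where all nonzero weights equal 1.

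\begin{theorem}[Weighted Strong Factorization]\label{Th:main}
Let $\phi:X_1\das X_2$ be a proper birational map between regular threefolds, restricting to an isomorphism on a dense open set $U$. Then there is a commutative diagram
$$\begin{array}{rcccl}
 & & W & & \\
 & \psi_1\swarrow & & \searrow \psi_2 & \\
X_1 & & \stackrel{\phi}{\das} & & X_2
\end{array}$$
in which $\psi_1$ and $\psi_2$ are composites of weighted blowings up with centers disjoint from $U$. If the sets $X_i\smallsetminus U$ are snc divisors, then the centers have normal crossings with their inverse images, in the sense that the $\psi_i$ are towers (Definition \ref{Def:tower}).
\end{theorem}

The theorem covers smooth complete threefolds over every field, including fields of characteristic 2, 3 and 5. It also covers regular arithmetic threefolds.

\subsection{The strong factorization conjecture}

The conjecture goes back to Hironaka \cite{Hi1}; we follow the formulation of Abramovich, Karu, Matsuki and W{\l}odarczyk \cite[Conjecture 0.2.1]{AKMW}. It asks for the same diagram with ordinary blowings up. Theorem \ref{Th:main} falls short of this: our centers carry weights, so $W$ and the intermediate schemes may have simplicial toric singularities. We return to this point in Section \ref{Sec:problems}.

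\subsection{Earlier work}

In characteristic 0, weak factorization, where blowings up and down may alternate, was proved in \cite{AKMW} and \cite{W2}, and extended to quasi-excellent schemes in \cite{AT}. For threefolds in characteristic 0, Cutkosky's toroidalization theorem \cite{Cu} reduces strong factorization to the toric case. Adiprasito and Pak \cite{AP} settled the weighted toric case in all dimensions, and Tschinkel and Zhang \cite{TZ} have recently settled the unweighted toric case in dimension 3.

Neither route to the toric case is available in positive or mixed characteristic. The method of \cite{AKMW} needs a resolution of a birational cobordism, which has dimension 4, and the corresponding statements in \cite{AKMW} and \cite{AT} are conditional. Cutkosky's method passes through toroidalization of morphisms to surfaces, which fails under wild ramification. Unconditional results in the literature concern special situations, such as Danilov's theorem on morphisms with one-dimensional fibers \cite{Da}.

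\subsection{Relation with the minimal model program}

It is noted in \cite{AKMW} that Mori's program factors a birational morphism into elementary steps, but that it is not known how to turn these into blowings up. In characteristic 0, the steps between terminal threefolds were later analyzed by Chen and Hacon \cite{CH}. We use a logarithmic program instead, and show that its steps are already toric.

\begin{theorem}\label{Th:mmp-intro}
Let $X\to Y$ be a projective birational morphism of regular threefolds. Suppose that it is an isomorphism outside an snc divisor $D_Y$ whose reduced inverse image $D_X$ is snc. Then in any $(K_X+D_X)$-minimal model program over $Y$, all models have simplicial toric singularities, every divisorial contraction is a weighted blowing down, every flip is locally toric, and the last model is toroidal over $Y$.
\end{theorem}

The proof runs through the program backwards. A Cox ring attaches to each step a birational cobordism, in the spirit of \cite{W1} and \cite{HK}. We show that the cobordism is regular as soon as its {\em outgoing} end is regular. Thus no fourfold has to be resolved.

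\subsection{From weak to strong factorization}

Theorem \ref{Th:mmp-intro} connects $X$ and $Y$ by weighted blowings up and down in alternating order. The passage to a strong factorization is the weighted and logarithmic form of \cite[Problem 6.1.1]{AKMW}. We solve it in Theorem \ref{Th:confluence}: two towers over one threefold have a common tower, which is moreover their least upper bound up to toroidal modification. The key is a cancellation property of N\'eron blowings up. Chains of such blowings up are familiar from Sathaye's work on affine planes over discrete valuation rings \cite{Sa}.

\subsection{Outline of the paper}

Section \ref{Sec:prelims} introduces orbifold models and towers, and lists the results we quote. In Section \ref{Sec:cobordism} we prove Theorem \ref{Th:mmp-intro}. In Section \ref{Sec:neron} we describe how a coordinate transforms under a tower. This is used in Section \ref{Sec:principalization} to principalize the ideal of a weighted center, without blowing up more than necessary. Theorem \ref{Th:main} is proved in Section \ref{Sec:proof}.

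\section{Preliminaries}\label{Sec:prelims}

\subsection{Resolution and models}\label{Sec:models}

We use two facts about a regular threefold. The inverse image of a nowhere dense closed subset can be made an snc divisor by blowing up regular centers over that subset \cite{CJS}. A nonzero ideal can be made invertible by blowing up regular centers over its zero set (\cite[Proposition 4.4]{CP1}; see \cite{CP2} for the excellent setting).

A proper modification which is trivial over $U$ is dominated by the blowing up of an ideal which is trivial on $U$ \cite{RG}. Hence it is dominated by a regular projective modification in which the complement of $U$ is an snc divisor.

\begin{lemma}\label{Lem:reduction}
In the situation of Theorem \ref{Th:main} there is a regular threefold $X$, with $X\smallsetminus U$ an snc divisor, and projective birational morphisms $X\to X_i$ which are isomorphisms over $U$ and commute with $\phi$.
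\end{lemma}

{\bf Proof.} Apply the preceding remark to the graph of $\phi$ over $X_1$, obtaining $X'$. Apply it again to $X'\to X_2$, obtaining $X$. Since $X\to X_2$ is projective, so is $X\to X'$. \qed

From now on $Y$ is a regular threefold with function field $\cK$, $D_Y$ is an snc divisor, and $U=Y\smallsetminus D_Y$. A {\em model} is a normal scheme $X$, projective and birational over $Y$, and isomorphic to $Y$ over $U$. Its {\em boundary} is the reduced divisor $D_X=X\smallsetminus U$. A {\em stratum} is an irreducible component of an intersection of boundary components. A {\em curve} is an irreducible closed subset of codimension 2. We normalize canonical divisors by $K_Y+D_Y=0$, so that $K_X+D_X$ is an effective divisor which is exceptional over $Y$.

\subsection{Graded rings and toric charts}\label{Sec:graded}

A {\em graded-local ring} is a $\ZZ^I$-graded domain $R$, finitely generated over an excellent local ring $R_0$, all of whose pieces $R_\alpha$ have rank one over $R_0$. It has a unique maximal homogeneous ideal $\fm$. By the dimension formula, $\hgt\fm-\dim R_0$ is the corank in $\ZZ^I$ of the group of degrees of homogeneous units. The singular locus of $R$ and the non-snc locus of a homogeneous divisor are defined by homogeneous ideals, so both conditions can be tested at $\fm$.

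Suppose that $R$ is regular. {\em Coordinates} are homogeneous elements forming a regular system of parameters at $\fm$. A {\em monomial} is a product of coordinates and a homogeneous unit. By Nakayama's lemma every $R_\alpha$ is generated by monomials, and so is the maximal ideal of $R_0$. Together with the formula for $\hgt\fm$, this says that the monomials of degree 0 make $R_0$ log regular in the sense of Kato \cite{Ka}.

We freely use the toric dictionary for log regular schemes. Subdivisions of the cone give modifications. Fractional ideals defined by monomial valuations are generated by monomials. The scheme is regular exactly where its monoid is free. The log canonical divisor is Cartier, and log discrepancies are nonnegative and vanish exactly on monomial valuations.

\subsection{Cox spaces and orbifold models}

Let $X$ be a $\QQ$-factorial model with boundary components $D_i$, $i\in I$. Put $D_\alpha=\sum\alpha_iD_i$ and
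$$\cC_X=\bigoplus_{\alpha\in\ZZ^I}\cO_X(D_\alpha)\,s^\alpha\subset\cK[s_i^{\pm1}],\qquad \hat X=\Spec_X\cC_X .$$
The {\em Cox space} $\hat X$ is normal and of finite type over $X$. It is a $\Gm^I$-torsor over the locus where all $D_i$ are Cartier. Each $s_i$ cuts out a prime divisor $\hat D_i$, and we put $\hat D_X=\sum\hat D_i$. The stalk $\cC_{X,P}$ is graded-local, and $\hgt\fm$ is the codimension of $P$. We identify points of $X$ with homogeneous points of $\hat X$.

If $\fa\subset\cO_X$ is an ideal which is trivial on $U$, we write $\fa\,\cC_X=s^\beta\fb$ with $\beta_i=\ord_{D_i}\fa$. We call $\fb$ the {\em weak transform} of $\fa$.

\begin{definition}
An {\em orbifold model} is a $\QQ$-factorial model $X$ such that $\hat X$ is regular and $\hat D_X$ is snc. A {\em coordinate system at $P\in X$} is a system of coordinates of $\cC_{X,P}$ which contains every $s_i$ with $P\in D_i$. These $s_i$ are the {\em boundary coordinates}.
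\end{definition}

A coordinate system gives a toric chart at $P$. Its cone is simplicial, with one ray for each coordinate.

\subsection{Weighted blowings up}

\begin{definition}\label{Def:tower}
Let $X$ be an orbifold model. Let $\nu$ be a divisorial valuation of $\cK$ whose center $C$ lies in $D_X$ and has codimension at least 2. Suppose that at each point of $C$ there is a coordinate system in which $\nu$ is monomial. The {\em weighted blowing up} of $\nu$ is
$$X'=\Proj_X\bigoplus_{k\ge0}\{f\in\cO_X:\nu(f)\ge k\}.$$
It is {\em toroidal} if only boundary coordinates have nonzero weight. A {\em (toroidal) tower} is a composite of (toroidal) weighted blowings up.
\end{definition}

In the chart at $P$, the morphism $X'\to X$ is the star subdivision at $\nu$. We also write $\nu$ for the corresponding monomial valuation of $A=\cC_{X,P}$, which vanishes on units. Initial forms are denoted by a bar.

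\begin{lemma}\label{Lem:wb}
The model $X'$ is an orbifold model. If $E$ is the exceptional divisor, then over $\Spec\cO_{X,P}$ the divisor $\hat E$ is the complement in $\Spec\gr_\nu A$ of the zero set of the irrelevant ideal. If an ideal has weak transform $\fb$ on $X$, then its weak transform on $X'$ restricts on $\hat E$ to the ideal generated by the initial forms of weight $\nu(\fb)$ of elements of $\fb$.
\end{lemma}

{\bf Proof.} Let $R$ be the ring of sections of $\cC_{X'}$ over $\cO_{X,P}$. Its graded pieces are the steps of the $\nu$-filtrations of the pieces of $A$. Hence $R/s_ER=\gr_\nu A$. Since $-E$ is ample, this gives the description of $\hat E$ and of the weak transform. The ring $\gr_\nu A$ is a polynomial ring in the initial forms of the coordinates of positive weight, over the quotient of $A$ by these coordinates. So $\hat X'$ is regular, with snc boundary, along $\hat E$. \qed

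\subsection{Toroidal towers}

Let $X$ be an orbifold model. The valuations which are monomial in the boundary coordinates form a simplicial cone complex $\Delta_X$, with one cone for each stratum. Its rational rays are the divisors of log discrepancy 0 over $(X,D_X)$. Toroidal towers correspond to sequences of rational star subdivisions of $\Delta_X$.

The theorem of Adiprasito and Pak \cite[Theorem 1.1]{AP} says, in particular, that two rational triangulations of a simplex have a common refinement which is obtained from each by rational star subdivisions. We only need this for segments and triangles.

\begin{lemma}\label{Lem:AP}
Two rational simplicial subdivisions $\Delta_1,\Delta_2$ of $\Delta_X$ have a common refinement obtained from each by rational star subdivisions.
\end{lemma}

{\bf Proof.} We treat the cones $\sigma$ of $\Delta_X$ one at a time. Suppose that $\Delta_1$ and $\Delta_2$ already agree on a subcomplex. Replace both by their barycentric subdivisions. They still agree on the subcomplex, and now each of their cones is a join $\tau'*\tau''$ which meets $\sigma$ exactly in the face $\tau'$. Apply \cite{AP} on $\sigma$, obtaining a common refinement $\Theta$. The same star subdivisions, performed in $\Delta_i$, replace $\tau'*\tau''$ by $\Theta|_{\tau'}*\tau''$. So the results agree on the subcomplex and on $\sigma$. \qed

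\begin{lemma}\label{Lem:crepant}
Let $X'\to X$ be a morphism from a $\QQ$-factorial model to an orbifold model. Suppose that all its exceptional divisors have log discrepancy $0$ over $(X,D_X)$.
\begin{enumerate}
\item If $X=Y$, then $X'$ is an orbifold model.
\item If $X'$ is an orbifold model, then $X$ and $X'$ have a common toroidal tower.
\end{enumerate}
\end{lemma}

{\bf Proof.} There is an exceptional divisor $-\sum h_jE_j$ which is ample over $X$, and
$$X'=\Proj_X\bigoplus_k\{f:\ord_{E_j}f\ge kh_j\text{ for all }j\}.$$
So $X'$ is toric in every chart. Its fan is simplicial, and all new rays lie in the face spanned by the boundary rays. It is therefore the join of a subdivision of that face with the remaining rays. Thus $X'$ is determined by a subdivision of $\Delta_X$, and (2) follows from Lemma \ref{Lem:AP}.

In case (1) the pair $(X',D_{X'})$ is log regular. Since each $\cO(D_\alpha)$ is generated by monomials, the quotient of $\cC_{X',P}$ by the $s_i$ with $P\in D_i$ is a Laurent polynomial ring over the local ring of the stratum through $P$. It is regular of the expected codimension. \qed

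\begin{definition}
For orbifold models, we write $X'\succeq X$ if some toroidal tower over $X'$ admits a morphism of models to $X$.
\end{definition}

Call an ideal a {\em boundary ideal} if it is locally integral over a sum of invertible ideals which are trivial on $U$. This class is stable under pullback. A boundary ideal $\fa$ becomes invertible on any toroidal tower on whose cones the function $\nu\mapsto\nu(\fa)$ is linear, and such towers exist by Lemma \ref{Lem:AP}. Conversely, a toroidal weighted blowing up is the normalized blowing up of a boundary ideal. It follows that $\succeq$ is transitive.

\begin{lemma}\label{Lem:antisym}
If $X'\succeq X$ and $X\succeq X'$, then $X$ and $X'$ have a common toroidal tower.
\end{lemma}

{\bf Proof.} Log discrepancies do not increase on passing to a higher orbifold model, and toroidal towers preserve them. So they are the same for $X$ and $X'$, and Lemma \ref{Lem:crepant} applies. \qed

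\subsection{The minimal model program}\label{Sec:mmp}

We use the following special case of \cite[Theorems 2 and 9]{Ko2}. It holds in every characteristic, because all contracted curves lie in the reduced boundary. Over perfect fields it is due to Hacon and Witaszek \cite{HW}; see also \cite{TY} for schemes over a Dedekind base.

\begin{theorem}\label{Th:Kollar}
Let $X$ be a regular model with snc boundary. Then there is a finite sequence $X=X_0\das\cdots\das X_l$ of $(K+D)$-divisorial contractions and flips over $Y$, such that each $(X_i,D_{X_i})$ is a $\QQ$-factorial dlt model and $K_{X_l}+D_{X_l}$ is nef over $Y$.
\end{theorem}

We also use two standard facts about excellent dlt pairs \cite[2.31 and 4.8]{Ko1}.
\begin{enumerate}
\item[(D1)] At a point of codimension 2 outside the snc locus, the reduced part of the boundary is regular.
\item[(D2)] The normalization of a component of the reduced boundary, with its different, is again dlt. Its log canonical centers map onto log canonical centers of the original pair, so their generic points lie over the snc locus.
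\end{enumerate}

\begin{lemma}\label{Lem:cox-dlt}
Let $(X,D_X)$ be a $\QQ$-factorial dlt model, with $K_X+D_X=D_a$. Then $K_{\hat X}+\hat D_X$ is the divisor of $s^a$, and $(\hat X,\hat D_X)$ is dlt.
\end{lemma}

{\bf Proof.} We trivialize the canonical sheaf of $U\times\Gm^I$ using the invariant form on the torus. The formula holds over the regular locus of $X$, where $\hat X\to X$ is a torsor, and hence everywhere.

Let $\pi:W\to X$ be a regular model with snc boundary, and write
$$K_W+D_W=\pi^*(K_X+D_X)+\sum b_EE,\qquad b_E\ge0.$$
Give $W\times(\PP^1)^I$ the snc boundary formed by $D_W$ and the toric boundary. Let $w$ be a divisorial valuation centered on $\hat X$, and let $v=w|_\cK$. Then $w(s_i)=v(D_i)$. So the log discrepancy of $w$ over $\hat X$ equals its log discrepancy over $W\times(\PP^1)^I$ plus $\sum b_Ev(E)$. This is nonnegative. If it vanishes, then $v$ is trivial, or is centered on a stratum of $W$ which lies only on components with $b_E=0$. In both cases the center of $v$ on $X$ meets the snc locus, over which $(\hat X,\hat D_X)$ is snc. \qed

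\section{Birational cobordisms from the minimal model program}\label{Sec:cobordism}

\subsection{Two regularity criteria}

The first criterion is a special case of inversion of adjunction for big Cohen--Macaulay algebras \cite{MSTWW}. We include the short argument.

\begin{lemma}\label{Lem:adjunction}
Let $(R,\fm)$ be an excellent normal local domain, which is a quotient of a regular ring and has $\omega_R\cong R$. Let $s\in\fm$ be a prime element. Suppose that $\bar R=R/sR$ is regular in codimension $1$, and that its normalization $T$ is a regular local ring. Then $\bar R=T$.
\end{lemma}

{\bf Proof.} Let $n=\dim R$, and let $M$ be a balanced big Cohen--Macaulay $R$-algebra \cite{HH,An}. Then $\bar M=M/sM$ is such an algebra for $\bar R$. Suppose that $\bar R\ne T$. The conductor contains two elements $a,b$ which are part of a system of parameters, and so form a regular sequence on $\bar M$. For $t\in T$, the relation $b(at)=a(bt)$ shows that $at$ is uniquely divisible by $a$ in $\bar M$. This makes $\bar M$ a $T$-algebra.

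Since $T$ is regular and $\bar M$ has maximal depth, the Koszul complex shows that $\otimes_T\bar M$ is exact and faithful on modules of finite length. Therefore
$$H^{n-1}_\fm(\bar R)=H^{n-1}_\fm(T)\longrightarrow H^{n-1}_\fm(\bar M)$$
is injective. Its composite with $H^{n-1}_\fm(R)\to H^{n-1}_\fm(\bar R)$ factors through $H^{n-1}_\fm(M)=0$. Hence $H^{n-1}_\fm(\bar R)\to H^n_\fm(R)$ is injective. By duality $\omega_R\to\omega_{\bar R}\cong\omega_T\cong T$ is surjective. So $T$ is a cyclic $\bar R$-module, and $T=\bar R$. \qed

The second is a form of the familiar fact that a plt blowing up of a regular surface is a weighted blowing up.

\begin{lemma}\label{Lem:surface}
Let $A$ be an excellent regular local ring of dimension $2$, and let $\Sigma$ be a possibly empty part of a regular system of parameters. Let $\mu$ be a divisorial valuation centered at the closed point, and put $G=\gr_\mu A$. Suppose that, away from the vertex, $\Spec G$ is regular and the product of the initial forms of the elements of $\Sigma$ defines a reduced snc divisor. Then $\mu$ is monomial in a regular system of parameters containing $\Sigma$.
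\end{lemma}

{\bf Proof.} We first show that $G$ is normal. Let $V\to\Spec A$ be the normal modification whose only exceptional curve is the divisor $\Gamma$ of $\mu$. The functions of degree $k$ on the punctured spectrum of $G$ are the sections of
$$\cO_V(-k\Gamma)/\cO_V(-(k+1)\Gamma).$$
There are none for $k<0$. For $k\ge0$ the divisor $-(k+1)\Gamma-K_V$ is ample, since $K_V$ is a positive multiple of $\Gamma$. The relative vanishing theorem for excellent surfaces \cite[10.4]{Ko1}, applied on a resolution of $V$, gives $H^1(V,\cO_V(-(k+1)\Gamma))=0$. So every such section lies in $G_k$. Thus $G$ has depth 2 and is normal.

Choose parameters $y,z$ containing $\Sigma$ with $\mu(y)+\mu(z)$ maximal; this sum is bounded by the log discrepancy of $\mu$. If $\bar y,\bar z$ are algebraically independent over the field $G_0$, then $\mu$ is monomial.

Otherwise write $\mu(y):\mu(z)=b:c$ with $b,c$ coprime. Then $\bar y^c/\bar z^b$ is algebraic over $G_0$, so it lies in $G_0$. Choose $i,j$ with $ib+jc=1$ and put $\theta=\bar y^i\bar z^j$. Up to scalars, $\theta^b=\bar y$ and $\theta^c=\bar z$, so $\theta\in G$. The least positive degree in $G$ is $\min(\mu(y),\mu(z))$. So we may assume that $b=1$ and $\bar z=\lambda\bar y^c$. Maximality forces $z\in\Sigma$. Then $\bar z$ is reduced, so $c=1$, and maximality forces $y\in\Sigma$ too. But then $\bar y\bar z$ is not reduced, a contradiction. \qed

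\subsection{Construction of the cobordism}\label{Sec:construction}

Let $(X,D_X)$ be a $\QQ$-factorial dlt model. Let $g:X\to Z$ be a $(K_X+D_X)$-negative extremal contraction over $Y$. We let $X^+=Z$ if $g$ is divisorial, and let $X^+$ be the flip otherwise. Fix a contracted curve $C$ and put $d(\alpha)=D_\alpha\cdot C$. We write $d(f)$ for the value of $d$ on the degree of a homogeneous element $f$.

Some effective divisor which is exceptional over $Y$ is anti-ample, so there is a boundary component $S$ with $S\cdot C<0$. The pullback of $D_Y$ is numerically trivial and has support $D_X$, so there is also a component $S'$ with $S'\cdot C>0$. Let $s,s'$ be the corresponding variables. In the divisorial case $S$ is the exceptional locus.

Fix a point $z\in Z$ over which $g$ is not an isomorphism, and localize $Z$, $X$ and $X^+$ at $z$. Put
$$R=H^0(X,\cC_X),\qquad B=\Spec R .$$
If $d(\alpha)=0$, then a multiple of $D_\alpha$ is pulled back from a Cartier divisor on $Z$. If $d(\alpha)>0$, then $D_\alpha$ is ample. If $d(\alpha)<0$, then its section ring defines $X^+$. It follows that $R$ is a normal graded-local ring, that all homogeneous units have $d=0$, and that $\hgt\fm=\dim\cO_{Z,z}+1$.

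Let $B_+$ be the open set where some element with $d>0$ is invertible, and define $B_-$ similarly. Then $B_+=\hat X$. For a flip, $B_-=\hat X^+$. For a divisorial contraction, every element with $d<0$ is divisible by $s$, and
$$B_-=\{s\ne0\}=\hat X^+\times\Gm .$$
The height formula, applied at generizations of $z$, shows that the complement of $B_+\cup B_-$ has codimension at least 3.

\begin{proposition}\label{Prop:cobordism}
If $X^+$ is an orbifold model, then $B$ is regular and $\prod s_i$ defines an snc divisor on it. In particular, $X$ is an orbifold model.
\end{proposition}

Let $T$ be the normalization of $R/s'R$. Its {\em boundary} is the divisor of the product of the variables $s_i$ other than $s'$.

By Lemma \ref{Lem:cox-dlt} and (D1), $R/s'R$ is regular in codimension 1. Hence $B$ is regular at the points of codimension 2 on $\{s'=0\}$, and the different on $\Spec T$ is just the boundary. We claim:
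\begin{equation}\tag{$*$}
\Spec T\text{ is regular, with snc boundary, over }B_+\cup B_- .
\end{equation}
Over $B_-$ this is the hypothesis. A homogeneous point over $B_+\smallsetminus B_-$ lies on $\{s=0\}$ and has codimension at most 2 in $\Spec T$. By (D2) and (D1), either it lies over the snc locus of $\hat X$, or the boundary is regular there. Since the boundary is a Cartier divisor, $(*)$ follows.

In the next two subsections we show that $T$ is graded-local and regular, with snc boundary. By Lemma \ref{Lem:cox-dlt} we have $\omega_R\cong R$. So Lemma \ref{Lem:adjunction} then gives $R/s'R=T$, and Proposition \ref{Prop:cobordism} follows.

\subsection{Divisorial contractions}

The ring $T_0$ is the local ring at $z$ of the normal surface $g(S')$, so $T$ is graded-local. The normalization of $S'$ has connected closed fiber over $\Spec T_0$, and this fiber maps into $S$. So the inverse image of $S$ in it is connected. By $(*)$ it is irreducible, and $T/sT$ is a domain.

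Let $\mu$ be the $s$-adic valuation of $T$, and put $A=T[1/s]$. This is a regular graded-local ring whose maximal homogeneous ideal has height at most 2. Define a valuation $\mu'$ on homogeneous elements by
$$\mu'(f)=\mu(f)-d(f)/d(s).$$
It vanishes on $s$ and on the units of $R$. A power of any homogeneous $f\in A$, multiplied by such elements, lies in $T_0$; so $\mu'\ge0$ on $A$. Moreover
$$\gr_{\mu'}A=(T/sT)[s^{\pm1}],$$
and the irrelevant ideal is generated by the elements of $T/sT$ with $d>0$. By $(*)$, this ring is regular, with snc boundary, away from the zero set of the irrelevant ideal.

If the center of $\mu'$ is a principal prime $(c)$, then $\gr_{\mu'}A=(A/cA)[\bar c]$. Regularity and the snc property for $\bar c\ne0$ then imply the same everywhere. Otherwise $\mu'$ is centered at the maximal homogeneous ideal, which has height 2. It is divisorial, because the irrelevant ideal has height 2. Now Lemma \ref{Lem:surface} applies, with $\Sigma$ the set of boundary coordinates. In both cases $T/sT$ is regular with snc boundary, and hence so is $T$.

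\subsection{Flips}

Here $z$ has codimension 3. We proceed in three steps.

{\sc Step 1.} {\em The surface $S'$ before and after the flip.}
Every flipping curve lies in $S$. By (D2), the inverse image of $S'$ in the normalization of $S$ is a disjoint union of irreducible curves. If one of them were contracted, it would have negative self-intersection, contradicting $S'\cdot C>0$. So the normalization $V_0$ of $S'$ is finite over $Z$.

The transform $V\subset X^+$ of $S'$ is normal, and it contains the connected closed fiber of $X^+\to Z$. Thus we have a proper birational morphism $h:V\to V_0$ contracting the flipped curves $C_j$, and $V_0=\Spec T_0$ is local. A flip strictly increases log discrepancies along the flipped locus, so no $C_j$ is a log canonical center. Hence no $C_j$ lies on a second boundary component.

The part of $\Spec T$ over $B_+$ is the spectrum of a graded-local ring $A$ with $A_0=T_0$. By $(*)$ it is regular, with coordinates $s,x$. If a second boundary variable is a nonunit in $A$, we take it for $x$. This makes $V_0$ log regular; let $\Theta$ be its toric boundary.

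{\sc Step 2.} {\em The curves $C_j$ are toric over $V_0$.}
Let $\Theta_0$ be the different on $V_0$. At the generic point of a curve not in $\Theta$, the ring $A$ acquires units in every degree. So $\hat X\to X$ is a torsor there, and $X$ is regular. Hence $\Theta_0\le\Theta$.

The different $\Theta_V$ on $V$ is effective, $h_*\Theta_V=\Theta_0$, and $K_V+\Theta_V$ is $h$-ample. By the negativity lemma, each $C_j$ has log discrepancy less than 1 over $(V_0,\Theta_0)$. The same then holds over $(V_0,\Theta)$, where log discrepancies are nonnegative integers. So this log discrepancy is 0, and $\ord_{C_j}$ is monomial.

{\sc Step 3.} {\em The ring $T$ is regular.}
The prime divisors of $\Spec T$ which do not meet $B_+$ lie over the curves $C_j$. Let $\mu_j$ be their valuations. Then
$$T=\{f\in A:\mu_j(f)\ge0\text{ for all }j\},$$
so by Step 2 every $T_\alpha$ is generated by monomials.

The $\mu_j$ vanish on all boundary variables, and on the homogeneous units of $A$ with $d=0$. Let $u$ be a homogeneous unit of $A$ with the least positive value of $d$; then $\mu_j(u)>0$. Put
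$$\Pi=\{(k,l)\in\ZZ\times\NN:\ k\mu_j(u)+l\mu_j(x)\ge0\text{ for all }j\}.$$
The maximal homogeneous ideal of $T$ has height 3. It is generated by $s$ and the monomials $u^kx^l$ with $0\ne(k,l)\in\Pi$. So $T$ is log regular there, with monoid $\NN\oplus\Pi$. The stratum with monoid $\Pi$ has $s\ne0$, so it lies over $B_-$, where $T$ is regular. Therefore $\Pi\cong\NN^2$, and $T$ is regular with $s$ as a coordinate. If $x$ is a boundary variable, then $\Pi=\NN^2$ and $x$ is a coordinate too. All other boundary variables are units in $T$.

This completes the proof of Proposition \ref{Prop:cobordism}. \qed

\subsection{The steps are toric}

The following is a precise form of Theorem \ref{Th:mmp-intro}.

\begin{theorem}\label{Th:mmp}
In any sequence as in Theorem \ref{Th:Kollar}, every $X_i$ is an orbifold model. Every divisorial contraction is a weighted blowing up. Every flip is, locally on its base, the exchange of the diagonals of a cone over a quadrilateral. Consecutive members of the sequence $X_0,\ldots,X_l,Y$ have a common tower.
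\end{theorem}

{\bf Proof.} The divisor $K_{X_l}+D_{X_l}$ is effective, exceptional and nef over $Y$, so it is zero. By Lemma \ref{Lem:crepant}, $X_l$ is an orbifold model and has a common toroidal tower with $Y$. By descending induction, Proposition \ref{Prop:cobordism} applies to every step $X\das X^+$.

Choose coordinates $x_0,\ldots,x_n$ of $R$ containing the variables $s_i$ which lie in $\fm$. They make $\cO_{Z,z}$ log regular. Both $X$ and $X^+$ are of the form $\Proj\bigoplus_kR_{k\alpha}$, so they are toric over $\cO_{Z,z}$. At any point of $X$ or $X^+$, the $x_j$ which vanish there give part of a coordinate system.

In the divisorial case take $x_0=s$. Up to powers of $s$, the remaining $x_j$ form a coordinate system at $z$, and $\ord_S$ is monomial in it.

For a flip, $n=3$. Both contractions are small, so two coordinates have $d>0$ and two have $d<0$. Thus the cone of $z$ is a cone over a quadrilateral, and $X$, $X^+$ are its two triangulations. They have the same star subdivision at the crossing of the diagonals. Doing this at each of the finitely many points $z$ gives a common tower. \qed

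\begin{remark}
It is essential that the exceptional locus lies over an snc divisor of $Y$. Blow up the origin of ${\mathbb A}^3$, and then a smooth conic in the exceptional plane. With the two exceptional divisors as boundary, the plane is the locus of a $(K+D)$-negative extremal ray. After contracting it, the boundary of the Cox space is a quadric cone.
\end{remark}

\section{N\'eron blowings up}\label{Sec:neron}

\subsection{A cancellation lemma}

Fix a regular local ring $O$ of dimension 3 and a regular parameter $\tau$. We consider regular local rings $A$ of dimension 3 which are birationally dominated by $O$ and contain $\tau$. An element $y\in A$ is {\em transversal} if $\tau,y$ are part of a regular system of parameters.

If $y$ is transversal and $y\in\tau O$, let $A\langle y\rangle$ be the localization of $A[y/\tau]$ dominated by $O$. This is a {\em N\'eron blowing up}. Modulo $\tau$, it is a localization of a polynomial ring in one variable over the discrete valuation ring $A/(\tau,y)$. So it is again regular, and it has dimension 3 by the dimension formula. Moreover:
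\begin{equation}\tag{$\dagger$}
\text{if }\fm_A=(\tau,y,t),\text{ then }t\text{ is transversal in }A\langle y\rangle .
\end{equation}
We say that $A$ {\em reaches} $O$ if a finite chain of N\'eron blowings up leads from $A$ to $O$.

\begin{lemma}\label{Lem:cancel}
Suppose that $A$ reaches $O$, and let $y\in A$ be transversal.
\begin{enumerate}
\item If $y\in\tau O$, then $A\langle y\rangle$ reaches $O$.
\item Write $y=\tau^ky'$ with $y'\in O\smallsetminus\tau O$. Then the image of $y'$ in $O/\tau O$ is a unit times a power of a regular parameter.
\end{enumerate}
\end{lemma}

{\bf Proof.} (1) We use induction on the length of the chain, which is positive since $y\notin\tau A$. Let $A\langle z\rangle$ be its first step. If $(\tau,y)=(\tau,z)$, then $A\langle y\rangle=A\langle z\rangle$. Otherwise the prime $\tau O\cap A$ contains two distinct primes of height 2, so it equals $\fm_A$. Write $\fm_A=(\tau,z,t)=(\tau,y,t')$. By $(\dagger)$ and induction, $A\langle z\rangle\langle t\rangle$ reaches $O$. This ring is a localization of $A[\fm_A/\tau]$, so it equals $A\langle y\rangle\langle t'\rangle$.

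(2) If $k>0$, replace $A$ by $A\langle y\rangle$ and $y$ by $y/\tau$, which is a unit or is transversal. So we may assume that $k=0$, and that $A\ne O$. Let $O=A'\langle z\rangle$ be the last step of the chain, with $\fm_{A'}=(\tau,z,t)$. The map $A'\to O/\tau O$ factors through the discrete valuation ring $A'/(\tau,z)$. So the image of $y$ is a unit times a power of $t$, and we conclude by $(\dagger)$. \qed

\subsection{Transforms of coordinates}

A point of an orbifold model is {\em free} if it has codimension 3 and lies on exactly one boundary component.

\begin{proposition}\label{Prop:power}
Let $W\to V$ be a tower. Let $w\in W$ be a free point, lying on the boundary component $F$, and let $P\in V$ be its image. Let $f\in\cO_{V,P}$ be a homogeneous unit times a power of a member of a coordinate system at $P$. Write $f=s_F^kf'$ in $\cC_{W,w}$, with $k=\ord_Ff$. Then the restriction of $f'$ to $\hat F$ is, at $w$, a unit times a power of a regular parameter.
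\end{proposition}

{\bf Proof.} For a boundary coordinate $f'$ is a unit, so we may assume that $f$ comes from a non-boundary coordinate. Let $V=W_0,\ldots,W_l=W$ be the members of the tower, and let $P_i\in W_i$ be the image of $w$. Fix a sufficiently divisible integer $N$. For a boundary component $D_j$ of $W_i$, put $c_j=N\ord_F(D_j)$. This is positive exactly when $P_i\in D_j$, because $F$ is the only boundary component through $w$. Set
$$A_i=\cC_{W_i,P_i}[\tau]/(s_j-\tau^{c_j})_j .$$
Up to a Laurent polynomial extension, $A_i/\tau A_i$ is the quotient of $\cC_{W_i,P_i}$ by the boundary coordinates. It is regular of dimension 3, and $\tau$ is not a zero divisor in $A_i$. Inverting $\tau$ embeds $A_i$ as a $\ZZ$-graded subring of $\cK[\tau^{\pm1}]$.

We compare $A_i$ and $A_{i+1}$ in a chart at $P_i$ in which $W_{i+1}\to W_i$ is toric. Let $y_r$ be the non-boundary coordinates, with rays $e_r$. Let $p=\sum c_j\rho_j$, where the $\rho_j$ are the primitive generators of the boundary rays. Let $p'$ be the analogous vector in the cone of $P_{i+1}$. The pullback of a boundary divisor is supported on the boundary, so $p'=p+\sum k_re_r$ with $k_r\in\NN$.

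The ring $A_{i+1}$ is generated over $\cO_{W_{i+1},P_{i+1}}$ by the elements $\chi\tau^n$, where $\chi\in\cK$ is a Laurent monomial, $n+\langle\chi,p'\rangle\ge0$, and $\langle\chi,e_r\rangle\ge0$ for all $e_r$ in the cone of $P_{i+1}$. Up to a unit of $A_i$,
$$\chi\tau^n=\tau^{\,n+\langle\chi,p'\rangle}\prod_r(y_r/\tau^{k_r})^{\langle\chi,e_r\rangle}.$$
Hence $A_{i+1}$ is a localization of $A_i[y_r/\tau^{k_r}]_r$.

Let $O$ be the localization of $A_l$ at its maximal homogeneous ideal, and localize every $A_i$ at the prime below it. These local rings have dimension at least 3 by the dimension formula. They have dimension at most 3, because $A_i/\tau A_i$ has a unit of nonzero degree, so that none of its homogeneous primes is maximal. Dividing the $y_r$ by one factor $\tau$ at a time, we see that $A_0$ reaches $O$. A non-boundary coordinate at $P$ is transversal in $A_0$. The proposition now follows from Lemma \ref{Lem:cancel}(2). \qed

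\section{Minimal principalization}\label{Sec:principalization}

\subsection{The statement}

\begin{proposition}\label{Prop:lub}
Let $W\to V$ be a tower over an orbifold model, and let $V'\to V$ be a weighted blowing up. Then there is a tower $W^+\to W$ such that $W^+$ is a least upper bound of $W$ and $V'$ for the preorder $\succeq$.
\end{proposition}

The morphism $V'\to V$ is the normalized blowing up of a valuation ideal $\fa$ of sufficiently divisible degree. Locally, $\fa$ is integral over an ideal generated by units times powers of coordinates, at least one of which is a boundary coordinate.

Call a weighted blowing up $W'\to W$ {\em forced} if every orbifold model $Z$ with $Z\succeq W$ and $Z\succeq V'$ satisfies $Z\succeq W'$. Toroidal blowings up are forced. It suffices to make $\fa$ invertible by a sequence of forced blowings up. We keep the letter $W$ for the current model, which is always a tower over $V$. We write $\fb$ for the weak transform of $\fa\cO_W$. Note that $\fb$ locally contains a monomial in the boundary coordinates.

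\begin{lemma}\label{Lem:forced}
Let $W'\to W$ be the weighted blowing up of $\nu$, with exceptional divisor $E$, and suppose that $\nu(\fb)>0$. Let $F_1,\ldots,F_r$ be the boundary components containing the center. If the new weak transform has no zero on the intersection of $E$ with the strict transforms of all the $F_i$, then $W'\to W$ is forced.
\end{lemma}

{\bf Proof.} Write $\fa\,\cC_W=s^\beta\fb$. Choose sufficiently divisible $k,k_i$ with $k\nu(\fb)=k_i\nu(F_i)$, and put
$${\mathfrak c}=\fa^k\cO_W(kD_\beta)+\sum_i\cO_W(-k_iF_i).$$
By hypothesis, ${\mathfrak c}$ generates the ideal of a positive multiple of $E$ in a neighborhood of $E$. So near the center, $W'$ is the normalized blowing up of ${\mathfrak c}$. On any model which maps to both $W$ and $V'$, the ideal ${\mathfrak c}$ becomes a boundary ideal. \qed

\subsection{The order of the weak transform}

We say that $W$ is {\em prepared} if $\fb$ does not vanish identically on any stratum. Equivalently, $\nu\mapsto\nu(\fa)$ is linear on the cones of $\Delta_W$. This can be arranged by a toroidal tower, and all later steps will preserve it.

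For $P\in D_W$, let $o(P)$ be the order at $P$ of the restriction of $\fb$ to the smallest stratum through $P$, computed on the Cox space. The order of a curve is the order of its generic point. If $o$ vanishes identically, then $\fa\cO_W$ is invertible. We write $\sim$ for equality of integral closures.

\begin{lemma}\label{Lem:free}
Let $P\in F$ be a free point with $o(P)=m>0$, and let $x=s_F$. Then $\fb$ contains a homogeneous element $f_1$ whose restriction to $\hat F$ is a unit times $y^m$, where $x,y$ are part of a coordinate system $x,y,z$. One of the following holds.
\begin{enumerate}
\item $\fb|_{\hat F}=(y^m)$, so $P$ lies on a curve of order $m$.
\item $\fb\sim(f_1,f_2,x^e)$ and $\fb|_{\hat F}\sim(y^m,z^n)$, where $n=n(P)\ge m$ is the order of $f_2$ modulo $(x,y)$.
\end{enumerate}
Here $f_1,f_2$ are transforms of powers of coordinates on $V$, as in Proposition \ref{Prop:power}.
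\end{lemma}

{\bf Proof.} At most two of the local generators of $\fa$ come from non-boundary coordinates. By Proposition \ref{Prop:power}, either (1) holds, or $\fb|_{\hat F}\sim(y^m,y'^{\,m'})$ with $m'\ge m$ and with $y,y'$ non-associated parameters. In the second case $y'$ is a unit times $z^c$ modulo $y$. For every valuation $v\ge0$ we then have
$$\min\bigl(mv(y),m'v(y')\bigr)=\min\bigl(mv(y),m'cv(z)\bigr).$$
This gives (2), with $n=m'c$. \qed

In case (2), $P$ is an isolated zero of $\fb$. Also, $\fb$ has finitely many zeros on the double curves. So $o$ has a maximum $m$. Assuming $m>0$, we lower it in three stages. We use Hironaka's characteristic polyhedra \cite{Hi2}, with weighted centers as in \cite{ATW}. The new weak transforms are computed by Lemma \ref{Lem:wb}.

\subsection{Curves of maximal order}

Let $C\subset F$ be a curve of order $m$, let $x=s_F$, and let $P\in C$. Put $A=\cC_{W,P}$. The ideal $\fb|_{\hat F}$ is divisible by the $m$-th power of an equation of $C$, while $o(P)\le m$. So any homogeneous lift $y$ of this equation belongs to a coordinate system, and $\fb|_{\hat F}=(y^m)$.

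Let $\nu_{y,\delta}$ give weight 1 to $x$ and weight $\delta$ to $y$. Let $\delta(y)$ be the largest $\delta$ with $\nu_{y,\delta}(\fb)\ge m\delta$. These numbers are positive, lie in $\frac1{m!}\ZZ$, and are bounded because $\fb$ contains a boundary monomial. Choose $y$ with $\delta=\delta(y)$ maximal.

One of the initial forms of $\fb$ is monic of degree $m$ in $\bar y$. We claim that, even at the generic point of $C$, the initial forms are not all multiples of one power $(\bar y-\lambda\bar x^\delta)^m$. If they were, the monic form would show that $\lambda^m\in A/(x,y)$. This ring is normal, so $\lambda$ would lift to a homogeneous element of $A$. Then $\delta(y-\lambda x^\delta)>\delta$, a contradiction.

For $\delta'\le\delta(y)$, the valuation $\nu_{y,\delta'}$ does not depend on $y$. Indeed, it is the only Rees valuation of $\fb^k+(x^{km\delta'})$ for divisible $k$. Together with the claim, this shows that no choice of $y$ at the generic point of $C$ gives a larger $\delta$. Hence $\delta$ and $\nu=\nu_{y,\delta}$ do not depend on $P$.

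Blow up $\nu$. The monic form does not vanish where $\bar x=0$, so the blowing up is forced. This form also has order at most $m$ at every point of every fiber. So the new model is prepared and $o\le m$. By the claim, the exceptional divisor contains no curve of order $m$. After finitely many such steps, no curve of order $m$ remains.

\subsection{Points on double curves}

Let $P\in F_1\cap F_2$ have order $m$, and choose coordinates $x_1,x_2,y$ with $x_i=s_{F_i}$. For $q\in\RR^2_{\ge0}$, let $\nu_{q,\delta}$ have weights $(q_1,q_2,\delta)$. Let $\varphi(q)$ be the largest $\delta$ with $\nu_{q,\delta}(\fb)\ge m\delta$.

The function $\varphi$ is the minimum of finitely many rational linear forms $\langle\alpha,q\rangle$, and it is positive in the interior of the quadrant. It vanishes on both axes, since no curve of order $m$ passes through $P$. Call $\alpha$ a {\em vertex} if $\varphi=\langle\alpha,\cdot\rangle$ on an open sector. For $q$ in that sector, the initial forms of $\fb$ under $\nu_{q,\varphi(q)}$ have the shape $\sum_j\lambda_j\bar y^{m-j}\bar x^{j\alpha}$. The vertex is {\em solvable} if $\alpha\in\NN^2$ and these forms are all multiples of one power $(\bar y-\lambda\bar x^\alpha)^m$.

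We can choose $y$ so that no vertex is solvable. Indeed, replacing $y$ by $y-\lambda x^\alpha$ does not decrease $\varphi$, and it removes the vertex $\alpha$ permanently. Suppose that this could be repeated indefinitely. Then the coordinates $y$ would converge to a formal parameter $\hat y$, and the vertices would be unbounded. So the vertex on one of the two axes would tend to infinity. For $i=1$ or $2$, the ideal $\fb|_{\hat F_i}$ would then be $(\hat y^m)$ after completion. By excellence it would be the $m$-th power of the ideal of a curve, which has been excluded.

With this $y$, blow up successively the valuations $\nu_{q,\varphi(q)}$, where $q$ runs through the interior rays along which $\varphi$ breaks. There is at least one such ray. By concavity, each center is a point on a double curve at which the weak transform vanishes. All new boundary cones lie on or below the graph of $\varphi$, where $\nu(\fb)=m\nu(y)$ is linear. So each new model is prepared, and each step is forced by Lemma \ref{Lem:forced}.

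At the end, the double curves on which the weak transform can have zeros over $P$ are those which correspond to vertices $\alpha$. The orders at these zeros are the multiplicities of the common irreducible factors of the initial forms at $\alpha$. They are less than $m$, since $\alpha$ is a vertex and is not solvable. The new divisors are projective surfaces whose open strata are affine. A curve of order $m$ in one of them would meet a double curve at a point of order at least $m$, so there is none.

We do this for each of the finitely many points $P$. After that, all points of order $m$ are free points as in Lemma \ref{Lem:free}(2).

\subsection{Isolated free points}

Let $P$ be such a point, and use the notation of Lemma \ref{Lem:free}. Let $\nu$ give weights $1,\delta/m,\delta/n$ to $x,y,z$, where $\delta$ is the largest number for which $\nu(\fb)\ge\delta$. The possible values of $\delta$ are bounded and have bounded denominators. Choose $y,z$ as in the lemma with $\delta$ maximal, and blow up $\nu$.

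Up to units, $\bar f_1\equiv\bar y^m$ modulo $\bar x$, and $\bar f_2\equiv\bar z^n$ modulo $(\bar x,\bar y)$. So the new weak transform has no zeros where $\bar x=0$. The blowing up is therefore forced, and the new zeros are finitely many free points of order at most $m$.

Let $P'$ be a new point of order $m$. We claim that $n(P')<n$. By Proposition \ref{Prop:power}, $\bar f_1$ is a unit times a power of a parameter at $P'$. It has order at least $m$ there, and it is monic of degree $m$ in $\bar y$. Hence
$$\bar f_1=\bigl(\bar y-h(\bar x,\bar z)\bigr)^m,$$
with $h$ homogeneous and divisible by $\bar x$. Changing $y$, we may assume that $h=0$. Now $\bar f_2(\bar x,0,\bar z)$ is monic of degree $n$ in $\bar z$, and its order at $P'$ is $n(P')$. So $n(P')\le n$.

If equality holds, this polynomial is $(\bar z-\lambda\bar x^j)^n$, and changing $z$ we may assume that $\lambda=0$. Then $P'$ is the point $\bar y=\bar z=0$. By Lemma \ref{Lem:free}, every initial form of $\fb$ of weight $\delta$ is integral over $(\bar y^m,\bar z^n)$ at $P'$. Such a form cannot involve $\bar x$. So $\delta$ can be increased in the new coordinates, a contradiction.

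Thus finitely many steps remove all points of order $m$. Proposition \ref{Prop:lub} follows by induction on $m$. \qed

\section{A proof of the factorization theorem}\label{Sec:proof}

\subsection{Common towers}

\begin{theorem}\label{Th:confluence}
Let $W\to V$ and $W'\to V$ be towers over an orbifold model. Then there is a model which is a tower over both $W$ and $W'$, and which is their least upper bound for $\succeq$.
\end{theorem}

{\bf Proof.} Let $W_i$ and $W'_j$ be the members of the two towers, with $W_0=W'_0=V$. By induction on $i+j$ we construct a least upper bound $Z_{i,j}$ of $W_i$ and $W'_j$ which is a tower over both. We start with $Z_{i,0}=W_i$ and $Z_{0,j}=W'_j$.

Let $i,j>0$. Apply Proposition \ref{Prop:lub} to the tower $Z_{i,j-1}\to W'_{j-1}$ and the blowing up $W'_j\to W'_{j-1}$. This gives a least upper bound of $W_i$ and $W'_j$ which is a tower over $W_i$. In the same way, $Z_{i-1,j}$ gives a least upper bound which is a tower over $W'_j$. By Lemma \ref{Lem:antisym} these two models have a common toroidal tower, which we take for $Z_{i,j}$. \qed

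\subsection{Conclusion of the proof}

By Theorem \ref{Th:confluence}, having a common tower is a transitive relation on orbifold models. Theorems \ref{Th:Kollar} and \ref{Th:mmp} then show that every regular model with snc boundary has a common tower with $Y$.

Now let $\phi:X_1\das X_2$ be as in Theorem \ref{Th:main}. If the sets $X_i\smallsetminus U$ are not snc divisors, we first make them so by blowing up regular centers disjoint from $U$, one component at a time. Let $X$ be as in Lemma \ref{Lem:reduction}. Taking $Y=X_i$, we obtain a common tower $W_i$ of $X$ and $X_i$, for $i=1,2$. The notion of a tower does not depend on the base $Y$. So Theorem \ref{Th:confluence}, with $Y=V=X$, gives a common tower $W$ of $W_1$ and $W_2$. It is a tower over both $X_1$ and $X_2$. This proves Theorem \ref{Th:main}. \qed

\section{Problems related to strong factorization}\label{Sec:problems}

\subsection{Removing the weights}

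Theorem \ref{Th:confluence} rests on the fact that each of our blowings up is forced, so that both sides arrive at the same least upper bound. An ordinary blowing up may go beyond this bound, and the excess must then be matched on the other side. We have not shown that the resulting process ends.

\begin{problem}
Can the weighted blowings up in Theorem \ref{Th:main} be replaced by blowings up with regular centers?
\end{problem}

The toric part of this question is settled by \cite{TZ}, independently of the characteristic.

\subsection{Higher dimensions}

Apart from resolution and the minimal model program, our argument depends on the fact that boundary components are surfaces. In Section \ref{Sec:cobordism} this makes the relevant extractions toric. In Lemma \ref{Lem:cancel} it ensures that two distinct centers meet only at the closed point. The remark after Theorem \ref{Th:mmp} shows what can go wrong on a three-dimensional boundary component.

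\begin{problem}
Let $X\to Y$ be a morphism as in Theorem \ref{Th:mmp-intro}, but of dimension at least $4$. Is there some sequence of weighted blowings down and locally toric flips from $X$ to a toroidal model over $Y$?
\end{problem}

\begin{thebibliography}{MSTWW}

\bibitem[AKMW]{AKMW} D. Abramovich, K. Karu, K. Matsuki and J. W{\l}odarczyk, {\em Torification and factorization of birational maps}, J. Amer. Math. Soc. 15 (2002); arXiv:math/9904135.

\bibitem[AT]{AT} D. Abramovich and M. Temkin, {\em Functorial factorization of birational maps for qe schemes in characteristic 0}, Algebra Number Theory 13 (2019).

\bibitem[ATW]{ATW} D. Abramovich, M. Temkin and J. W{\l}odarczyk, {\em Functorial embedded resolution via weighted blowings up}, Algebra Number Theory 18 (2024).

\bibitem[AP]{AP} K. Adiprasito and I. Pak, {\em All triangulations have a common stellar subdivision}, arXiv:2404.05930.

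\bibitem[An]{An} Y. Andr\'e, {\em La conjecture du facteur direct}, Publ. Math. IH\'ES 127 (2018).

\bibitem[CH]{CH} J. A. Chen and C. D. Hacon, {\em Factoring 3-fold flips and divisorial contractions to curves}, J. Reine Angew. Math. 657 (2011).

\bibitem[CJS]{CJS} V. Cossart, U. Jannsen and S. Saito, {\em Desingularization: invariants and strategy}, Lecture Notes in Math. 2270, Springer, 2020.

\bibitem[CP1]{CP1} V. Cossart and O. Piltant, {\em Resolution of singularities of threefolds in positive characteristic I}, J. Algebra 320 (2008).

\bibitem[CP2]{CP2} V. Cossart and O. Piltant, {\em Resolution of singularities of arithmetical threefolds}, J. Algebra 529 (2019).

\bibitem[Cu]{Cu} S. D. Cutkosky, {\em Toroidalization of dominant morphisms of 3-folds}, Mem. Amer. Math. Soc. 190 (2007).

\bibitem[Da]{Da} V. I. Danilov, {\em Decomposition of certain birational morphisms}, Izv. Akad. Nauk SSSR Ser. Mat. 44 (1980).

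\bibitem[HW]{HW} C. Hacon and J. Witaszek, {\em On the relative minimal model program for threefolds in low characteristics}, arXiv:1909.12872.

\bibitem[Hi1]{Hi1} H. Hironaka, {\em Resolution of singularities of an algebraic variety over a field of characteristic zero}, Ann. of Math. 79 (1964).

\bibitem[Hi2]{Hi2} H. Hironaka, {\em Characteristic polyhedra of singularities}, J. Math. Kyoto Univ. 7 (1967).

\bibitem[HH]{HH} M. Hochster and C. Huneke, {\em Infinite integral extensions and big Cohen--Macaulay algebras}, Ann. of Math. 135 (1992).

\bibitem[HK]{HK} Y. Hu and S. Keel, {\em Mori dream spaces and GIT}, Michigan Math. J. 48 (2000).

\bibitem[Ka]{Ka} K. Kato, {\em Toric singularities}, Amer. J. Math. 116 (1994).

\bibitem[Ko1]{Ko1} J. Koll\'ar, {\em Singularities of the minimal model program}, Cambridge Tracts in Math. 200, 2013.

\bibitem[Ko2]{Ko2} J. Koll\'ar, {\em Relative MMP without $\QQ$-factoriality}, Electron. Res. Arch. 29 (2021).

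\bibitem[MSTWW]{MSTWW} L. Ma, K. Schwede, K. Tucker, J. Waldron and J. Witaszek, {\em An analogue of adjoint ideals and PLT singularities in mixed characteristic}, J. Algebraic Geom. 31 (2022).

\bibitem[RG]{RG} M. Raynaud and L. Gruson, {\em Crit\`eres de platitude et de projectivit\'e}, Invent. Math. 13 (1971).

\bibitem[Sa]{Sa} A. Sathaye, {\em Polynomial ring in two variables over a D.V.R.: a criterion}, Invent. Math. 74 (1983).

\bibitem[TY]{TY} T. Takamatsu and S. Yoshikawa, {\em Minimal model program for semi-stable threefolds in mixed characteristic}, arXiv:2012.07324.

\bibitem[TZ]{TZ} Y. Tschinkel and Z. Zhang, {\em Oda's conjecture in dimension 3}, arXiv:2612.15257.

\bibitem[W1]{W1} J. W{\l}odarczyk, {\em Birational cobordisms and factorization of birational maps}, J. Algebraic Geom. 9 (2000).

\bibitem[W2]{W2} J. W{\l}odarczyk, {\em Toroidal varieties and the weak factorization theorem}, Invent. Math. 154 (2003).

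\end{thebibliography}
\end{document}
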